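\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{corollary}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}
\newtheorem{remark}[subsubsection]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{Im}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\V}{\mathbb V}
\newcommand{\PP}{\mathbb P}
\newcommand{\HH}{\mathbb H}
\newcommand{\sC}{\mathscr C}
\newcommand{\sD}{\mathscr D}
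\newcommand{\sM}{\mathscr M}
\newcommand{\sU}{\mathscr U}

\title{The number of moduli of curves carrying an $\operatorname{SL}_2$-local system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Suppose a family of $n$-punctured curves of genus $g$ carries an $\operatorname{SL}_2(\mathbb C)$-local system which is Zariski-dense on the fibers and non-scalar at each puncture. We show that the family has at most $2g-2+5n/6$ moduli, and that this is optimal for all $g$ and all $n\geq1$. If it has at least $2g-1+7n/9$ moduli, the local system comes from a representation of the modular group. For dominant families in genus zero, the bound says that finite braid group orbits have $n\leq 6$, a theorem of Lam--Landesman--Litt and Bronstein--Maret. The main new ingredient is a collar lemma for elliptic points of polydisk Shimura varieties, uniform in the field of definition.
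\end{abstract}

\maketitle

\section{Introduction}

Let $A_1,\dots,A_n\in\SL_2(\C)$ be non-scalar matrices which multiply to the identity and generate a Zariski-dense subgroup. They define a local system on an $n$-punctured line. The conjugacy class of the tuple has finite braid group orbit exactly when the projectivization of this local system extends over a family of punctured lines dominating $\sM_{0,n}$.

Lam, Landesman and Litt \cite{LLL} classified the local systems of geometric origin of this kind under two hypotheses: the punctures are generic, and some $A_i$ has infinite order. They deduced that a finite orbit with some $A_i$ of infinite order has $n\leq6$. Bronstein and Maret \cite{BM} removed the second hypothesis. These results give no information once the punctures satisfy a single algebraic relation. Here we assume neither hypothesis, and we allow any genus. We determine exactly how many moduli a family carrying such a local system can have, and we classify the local systems which come close to the maximum.

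\subsection{Main results}

Let $2g-2+n>0$. Let $\sC\to\sM$ be a smooth projective family of connected genus $g$ curves over a smooth connected quasi-projective complex variety, with $n$ disjoint sections. Write $\sC^\circ$ for the complement of the sections. The \emph{number of moduli} $\delta$ of the family is the dimension of the image of $\sM\to\sM_{g,n}$.

\begin{definition}\label{def:types}
An $\SL_2(\C)$-local system $\V$ on $\sC^\circ$ is \emph{non-degenerate} if its restriction to a fiber has Zariski-dense monodromy and has non-scalar local monodromy at all $n$ punctures.

It is \emph{of pullback type} if, on a dense Zariski open set $\sU\subset\sC^\circ$, its projectivization $\PP\V$ is isomorphic to $j^*\mathbb W$, where $j:\sU\to Y^\circ$ is a morphism to a smooth curve and $\mathbb W$ is a $\PGL_2(\C)$-local system on $Y^\circ$.

It is \emph{of modular type} if one can take $Y^\circ=\PP^1\setminus\{0,1728,\infty\}$, with $\mathbb W$ having local monodromy of order $3$ at $0$ and of order $2$ at $1728$.
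\end{definition}

In the last case $\mathbb W$ is a representation of $\PSL_2(\Z)=\Z/2*\Z/3$. The irreducible ones form a one-parameter family, the projectivized Burau representations of the three-strand braid group.

\begin{theorem}\label{thm:main}
Let $\V$ be a non-degenerate local system on a family of $n$-punctured genus $g$ curves with $\delta$ moduli.
\begin{enumerate}
\item We have
$$\delta\leq 2g-2+\frac{5n}{6}.$$
Equivalently, the family has codimension at least $g-1+n/6$ in $\sM_{g,n}$.
\item If $\delta\geq 2g-1+7n/9$, then $\V$ is of modular type.
\item For every $g$ and every $n\geq1$ with $2g-2+n>0$, there is an example with $\delta=\lfloor 2g-2+5n/6\rfloor$.
\end{enumerate}
\end{theorem}

Part (1) has the following dynamical form. Finite braid group orbits are the case $g=k=0$.

\begin{corollary}\label{cor:dynamics}
Let $\rho:\pi_1(\Sigma_{g,n})\to\SL_2(\C)$ be Zariski-dense and non-scalar at each puncture. Let $\sM\to\sM_{g,n}$ be a morphism from a smooth connected variety, with image of codimension $k$. If the conjugacy class of $\rho$ has finite orbit under $\pi_1(\sM)$, then
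$$n\leq 6(k+1-g).$$
\end{corollary}

For local systems of geometric origin we obtain a statement about an arbitrary pointed curve. Let $\operatorname{trdeg}(C,D)$ be the transcendence degree over $\Q$ of the residue field of the point $[C,D]$ of $\sM_{g,n,\Q}$. The genericity hypothesis of \cite{LLL} is that $g=0$ and $\operatorname{trdeg}(C,D)=n-3$.

\begin{corollary}\label{cor:geometric}
Let $C$ be a smooth projective complex curve of genus $g$, and let $D\subset C$ consist of $n$ points. Suppose $C\setminus D$ carries a non-degenerate local system $\V$ of geometric origin. Then $\operatorname{trdeg}(C,D)\leq 2g-2+5n/6$. If $\operatorname{trdeg}(C,D)\geq 2g-1+7n/9$, then $\V$ is of modular type.
\end{corollary}

\begin{corollary}\label{cor:equality}
Suppose $n\geq18$ and $\delta=2g-2+5n/6$. Then for a general fiber $(C,D)$ there are a line bundle $L$ of degree $n/6$ and sections $a_2\in H^0(L^2)$, $a_3\in H^0(L^3)$ such that $D$ is the zero divisor of $4a_2^3+27a_3^2$. The local system is of modular type, with $j=1728\cdot4a_2^3/(4a_2^3+27a_3^2)$.
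\end{corollary}

These statements are proved in Section~\ref{sec:proofs}.

\begin{remark}
We use the theorem of Bronstein and Maret, which rests on the computer-aided classification \cite{LT}, at exactly one point: to exclude dominant families with $g=0$, $n\in\{7,8\}$ and all local monodromies of finite order. The rest of the paper uses no classification of finite orbits or of reflection groups. In particular it gives a computer-free proof that $n\leq8$ for every Zariski-dense finite braid group orbit.

We do not claim that the threshold in Theorem~\ref{thm:main}(2) is optimal, and we do not classify the cases of equality with $n=6$ or $12$. The middle convolutions of finite complex reflection groups found in \cite{LLL} lie below this threshold, and we do not reprove that description.
\end{remark}

\subsection{Previous work}

\subsubsection{Finite orbits}
Finite orbits in genus zero were classified for $n=4$ by Lisovyy and Tykhyy \cite{LT}. The bound $n\leq6$ was conjectured by Tykhyy \cite{Tyk}. It was proved by Diarra \cite{Dia} for pullbacks, in \cite{LLL} when some local monodromy has infinite order, and in \cite{BM} in general. According to \cite{BM}, Deroin, Landesman, Litt and Tholozan independently excluded sufficiently large $n$. In positive genus there are no Zariski-dense finite orbits, by Biswas, Gupta, Mj and Whang \cite{BGMW}. All these bounds concern the case $\delta=3g-3+n$ of Theorem~\ref{thm:main}(1).

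\subsubsection{Non-abelian Hodge loci}
Landesman and Litt \cite{LL} showed that very general curves carry no local systems of geometric origin with infinite monodromy whose rank is small compared with the genus. Morris \cite{Mor} bounded the codimension of the corresponding loci in terms of the genus, rank and level. Hu and Zuo \cite{HZ} studied the algebraicity of such loci in rank two, also using the theorem of Corlette and Simpson. A codimension bound growing with $n$ cannot follow from the deformation theory of one complex variation of Hodge structure: for every $n$, the representations of Deroin and Tholozan \cite{DT} underlie such variations on all $n$-punctured lines.

\subsubsection{Volume estimates}
Our area estimate follows the method of Hwang and To \cite{HT}. Its case of cusps is essentially the estimate of Bakker and Tsimerman \cite{BT} for Hilbert modular varieties. Li \cite{Li} applied volume estimates to the elliptic points of compact Shimura surfaces of large discriminant. We need an explicit constant for elliptic points of every order, with any number of compact and non-compact places. The polynomial which provides it is built from the first step of J\o rgensen's iteration \cite{Jor}, and we use it in the manner of Smyth's auxiliary functions \cite{Smy}.

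\subsection{Sketch of proof}

Pullbacks are handled by the Riemann--Hurwitz formula. If $\V$ is not a pullback, it is defined over a ring of algebraic integers, and its non-unitary Galois conjugates have period maps to the hyperbolic plane. Each period map has a degree, which is a positive integer. Let $d_1\geq d_2\geq\dots\geq d_m$ be these degrees. We prove
$$\delta\leq 2g-1+n-d_1-d_2\qquad\text{and}\qquad n<9\,(d_1\cdots d_m)^{1/m}.$$
The first inequality comes from deforming two period maps at once. For the second, we surround the fixed point of each local monodromy by a region of the polydisk. The product formula shows that these regions are disjoint, and each puncture then contributes a definite amount to a weighted sum of the degrees. Since the first inequality involves two degrees, the constant $9$ is good enough to give the sharp constant $6$.

\subsection{Notation}

We write $\sD\subset\sC$ for the union of the sections, $(C,D)$ for the fiber over $s\in\sM$, and $C^\circ=C\setminus D$, with $D=\{x_1,\dots,x_n\}$. The hyperbolic plane $\HH$ has curvature $-1$ and area form $\omega$; we use both the disk and the upper half-plane as models. We normalize $dd^c$ so that $dd^c\log|z|$ is the Dirac mass at $0$.

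\section{Variations of Hodge structure and isomonodromy}\label{sec:vhs}

Throughout Sections~\ref{sec:vhs} and~\ref{sec:collars}, $\V$ is non-degenerate and not of pullback type, with monodromy $\rho:\pi_1(\sC^\circ)\to\SL_2(\C)$.

\subsection{Preliminaries on period maps}\label{ss:period}

\begin{theorem}[{\cite[Theorems 1 and 2]{CS}, \cite[Theorem A]{LPT}}]
Let $\rho$ be a Zariski-dense $\SL_2(\C)$-representation of the fundamental group of a smooth quasi-projective variety, which does not projectively factor through an orbicurve. Then $\rho$ is quasi-unipotent at infinity and its traces are algebraic integers. Every Galois conjugate of $\rho$ underlies a polarizable complex variation of Hodge structure, which comes from a family of abelian varieties.
\end{theorem}

Let $F$ be the number field generated by the numbers $(\tr\rho(\gamma))^2$. For each embedding $\sigma$ of $F$, choose an extension to an automorphism of $\C$, and let $\rho^\sigma$ be the conjugate representation. A Zariski-dense representation is determined, up to conjugacy in $\PGL_2$, by the squares of its traces. Hence $\rho^\sigma$ and $\rho^\tau$ are projectively conjugate only for $\sigma=\tau$, and traces of commutators lie in $F$.

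Each $\rho^\sigma$ is conjugate into $\SU(2)$ or $\SU(1,1)$, so $F$ is totally real. We call $\sigma$ \emph{compact} or \emph{non-compact} accordingly, and let $m$ be the number of non-compact embeddings. A non-compact $\sigma$ has a \emph{period map} $f_\sigma$. This is a $\rho^\sigma$-equivariant holomorphic map from the universal cover of $\sC^\circ$ to $\HH$. By Zariski-density it is non-constant on each fiber.

\begin{lemma}\label{lem:m}
We have $m\geq2$.
\end{lemma}
\begin{proof}
The adjoint traces lie in $\mathscr O_F$. So by \cite{Vin} the projective image of $\rho$ lies in $G(\mathscr O_F)$ for an $F$-form $G$ of $\PGL_2$, and $G$ is compact at the compact embeddings. If $m=0$ this group is finite, which is absurd. If $m=1$, the image lies in an arithmetic Fuchsian group $\Lambda$. The period map then descends to $\sC^\circ\to\Lambda\backslash\HH$, which is algebraic by \cite{Bor}. So $\V$ would be of pullback type.
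\end{proof}

Let $f=f_\sigma$ be a period map, and take local coordinates $(z,s)$ on $\sC$ in which the $i$-th section is $z=0$. The local monodromy is quasi-unipotent and non-scalar, so there are two cases.
\begin{itemize}
\item It is elliptic. In a disk coordinate $w$ centered at its fixed point, it is $w\mapsto e^{2\pi i\alpha}w$ with $\alpha\in(0,1)\cap\Q$. The function $z^{-\alpha}f$ is single-valued and bounded by $|z|^{-\alpha}$. So $f=z^\alpha\eta$ with $\eta$ holomorphic.
\item It is parabolic. In a suitable half-plane coordinate it is $w\mapsto w\pm1$. The function $e^{2\pi if}$ is single-valued, bounded, and non-zero for $z\neq0$. So the sign is $+$, and $e^{2\pi if}=z\eta$ with $\eta$ a unit. Here we put $\alpha=0$.
\end{itemize}
Write $\alpha_{i,\sigma}$ for $\alpha$. The bundle $f^*T_\HH$ descends to $\sC^\circ$. Extend it to a line bundle $L_\sigma$ on $\sC$ by taking $z^\alpha\partial_w$ as a local generator. The formulas above show that $df_\sigma$ is a holomorphic map $T_\sC(-\log\sD)\to L_\sigma$.

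\begin{definition}
The \emph{degree} of $f_\sigma$ is $d_\sigma=-\deg L_\sigma|_C$.
\end{definition}

The local generator has hyperbolic norm comparable to $|z|^\alpha$ in the elliptic case, and to $1/|\log|z||$ in the parabolic case. So the Poincar\'e--Lelong formula gives
\begin{equation}\label{eq:degree}
d_\sigma=\frac1{2\pi}\int_{C^\circ}f_\sigma^*\omega+\sum_{i=1}^n\alpha_{i,\sigma}.
\end{equation}
In particular $d_\sigma$ is a positive integer.

Let $Z_\sigma$ be the zero divisor of $df_\sigma:T_C(-D)\to L_\sigma|_C$. It has degree $2g-2+n-d_\sigma$. The Kodaira--Spencer map is the connecting map of
\begin{equation}\label{eq:tangent}
0\to T_C(-D)\to T_\sC(-\log\sD)|_C\to T_s\sM\otimes\mathscr O_C\to0,
\end{equation}
and has rank $\delta$ for general $s$. Applying $df_\sigma$ to \eqref{eq:tangent}, we see that it factors as
\begin{equation}\label{eq:KS}
T_s\sM\to H^0(L_\sigma|_{Z_\sigma})\hookrightarrow H^1(T_C(-D)).
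\end{equation}
The second map is injective because $L_\sigma|_C$ has negative degree.

\subsection{Independence of period maps}

The following argument is familiar from the theory of transversely projective foliations; compare \cite{Sca}. We write $\{f,z\}$ for the Schwarzian derivative along the fibers.

\begin{lemma}\label{lem:independent}
Let $\sigma\neq\tau$ be non-compact.
\begin{enumerate}
\item A general fiber $C$ has a non-constant meromorphic function which is invariant under every local biholomorphism of $C^\circ$ preserving a branch of $(f_\sigma,f_\tau)$.
\item The form $df_\sigma\wedge df_\tau$ is not identically zero on the universal cover of $\sC^\circ$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $z$ be a rational function on $\sC$ which is non-constant on the general fiber. The connection and the Hodge line bundle attached to $\rho^\sigma$ are algebraic. A rational section of that line bundle satisfies a second order equation along the fibers with rational coefficients, and $f_\sigma$ is the ratio of its two flat coordinates. So $\{f_\sigma,z\}$ is a rational function on $\sC$, and likewise $\{f_\tau,z\}$.

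Put $Q=\{f_\tau,z\}-\{f_\sigma,z\}$. The relative quadratic differential $Q\,dz^2$ does not depend on $z$. If it were zero, $\rho^\sigma$ and $\rho^\tau$ would be projectively conjugate on $\pi_1(C^\circ)$. This subgroup is normal and its image has trivial centralizer in $\PGL_2$, so they would be projectively conjugate on $\pi_1(\sC^\circ)$. Hence $Q\neq0$.

On a fiber, let $\zeta=\int\sqrt Q\,dz$, which is defined up to $\zeta\mapsto\pm\zeta+\text{constant}$. Then
$$R:=\{f_\sigma,\zeta\}=\frac1Q\left(\{f_\sigma,z\}-\frac{Q''}{2Q}+\frac{5(Q')^2}{8Q^2}\right)$$
is a rational function on $\sC$, independent of $z$. If $R$ were constant on a general fiber, then $f_\sigma$ would be a M\"obius function of $\zeta$, or of $e^{\lambda\zeta}$ for a constant $\lambda$. Its monodromy would then be solvable. So $R|_C$ is non-constant. It is built intrinsically from $(f_\sigma,f_\tau)$, which proves (1).

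Suppose $df_\sigma\wedge df_\tau=0$. Near a general point of $\sC^\circ$, the map $f_\tau$ is then a function of $f_\sigma$ alone. Computing with the coordinate $z=f_\sigma$, we see that the same holds for $R$. So $f_\sigma$ is locally constant on the general fibers of $R$. By Stein factorization, $R$ gives a topological fibration $j:\sU\to Y^\circ$ with connected fibers, from a dense Zariski open set to a smooth curve. The projective image under $\rho^\sigma$ of the fundamental group of a fiber of $j$ fixes a point of $\HH$, so it is abelian. It is normal in a Zariski-dense subgroup of $\PGL_2$, so it is trivial. Thus $\V$ is of pullback type, a contradiction.
\end{proof}

\subsection{Isomonodromy}

The first half of the next proof applies the deformation argument of \cite{LL,LLL} to two period maps together. The second half is modeled on the lemma of Arbarello and Cornalba \cite{AC} on torsion in normal sheaves.

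\begin{proposition}\label{prop:deformation}
Let $\sigma\neq\tau$ be non-compact. Then
$$\delta\leq 2g-1+n-d_\sigma-d_\tau.$$
The inequality is strict if $g\geq1$, $n\geq3$ and $d_\sigma=d_\tau=1$.
\end{proposition}
\begin{proof}
Let $s$ be general. Let $\mathscr Q$ be the cokernel of $T_C(-D)\to(L_\sigma\oplus L_\tau)|_C$. It has rank one and degree $2g-2+n-d_\sigma-d_\tau$. Let $\mathscr N$ be the quotient of $\mathscr Q$ by its torsion. By \eqref{eq:tangent} there is a map $T_s\sM\otimes\mathscr O_C\to\mathscr Q$, and the Kodaira--Spencer map factors through $H^0(\mathscr Q)$.

By Lemma~\ref{lem:independent}(2), the induced map to $\mathscr N$ is non-zero. So $\deg\mathscr N\geq0$, and $h^0(\mathscr N)\leq\deg\mathscr N+1$. Therefore
$$\delta\leq h^0(\mathscr Q)\leq\deg\mathscr Q+1,$$
as claimed. If $g\geq1$, equality forces $\mathscr N$ to be trivial.

Now suppose that $g\geq1$, $n\geq3$, $d_\sigma=d_\tau=1$, and equality holds. Then $\delta=\deg Z_\sigma=\deg Z_\tau\geq2$. We work over a small ball of general points of $\sM$, over which $Z_\sigma+Z_\tau+D$ is supported on disjoint holomorphic sections with constant multiplicities.

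\emph{Step 1: the critical points.} The first map in \eqref{eq:KS} is surjective, since $\delta=\deg Z_\sigma$. Let $z=0$ be a section of multiplicity $k\geq1$ in $Z_\sigma$. If it lies in $\sD$, the local monodromy is elliptic and $f_\sigma=z^{\alpha+k}\eta$. Derivatives in $s$ then vanish in $L_\sigma/z^kL_\sigma$, contradicting surjectivity. So it does not lie in $\sD$, and $f_\sigma=c(s)+z^{k+1}\eta$. Derivatives in $s$ are constant modulo $z^k$, so $k=1$.

Thus $Z_\sigma$ is reduced and disjoint from $D$, and the critical values $c_x(s)$ of $f_\sigma$, for $x\in Z_\sigma$, have independent differentials. The same holds for $\tau$. As $\deg\mathscr N=0$, the torsion of $\mathscr Q$ has length $\delta-1$. So $Z_\sigma\setminus Z_\tau$ is a single point $p$, and there is a point $q\in Z_\sigma\cap Z_\tau$.

\emph{Step 2: a common involution.} Choose a holomorphic vector field $v$ near $s$ with $v(c_p)=0$ and $v(c_q)=1$. The fiber of $\mathscr N$ at $p$ is that of $L_\sigma$, and the section of $\mathscr N$ defined by $v$ takes the value $v(c_p)=0$ there. As $\mathscr N$ is trivial, this section is zero. Hence $df_\sigma\wedge df_\tau$ vanishes on the surface lying over an integral curve of $v$.

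On this surface $df_\sigma\neq0$ at $q$, because $v(c_q)=1$. So near $q$ the map $f_\tau$ is a holomorphic function of $f_\sigma$. The local involution $\iota$ of $(C,q)$ which preserves $f_\sigma$ therefore preserves $f_\tau$.

\emph{Step 3: the contradiction.} As $c_p$ is non-constant, we may choose $s$ so that no non-trivial element of the projective image of $\rho^\sigma$ fixes $c_p(s)$. By Lemma~\ref{lem:independent}(1), the graph of $\iota$ lies in an irreducible algebraic curve in $C\times C$. Let $T$ be its normalization. The two projections $\pi_1,\pi_2:T\to C$ are surjective and distinct. By analytic continuation, near each point over $C^\circ\times C^\circ$, the pullbacks by $\pi_1$ and $\pi_2$ of suitable branches of $(f_\sigma,f_\tau)$ agree.

Choose $t\in T$ with $\pi_1(t)=p$, and let $x=\pi_2(t)$. If $x\in D$, then passing to the limit shows that a translate of $c_p(s)$ is the fixed point of a local monodromy, which is excluded. So $x\in C^\circ$. Comparing local degrees at $t$, we see that the local degree of $f_\sigma$ at $x$ is twice that of $f_\tau$. By Step 1, $x=p$.

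The two branches at $p$ differ by an element of $\pi_1(C^\circ)$ which fixes a translate of $c_p(s)$. This element acts trivially under $\rho^\sigma$, hence under $\rho^\tau$, so the branches coincide. As $f_\tau$ is injective near $p$, we get $\pi_1=\pi_2$, a contradiction.
\end{proof}

\section{Collars in the polydisk}\label{sec:collars}

Put $c_0=2\pi$ if the local monodromy at some $x_i$ has infinite order, and $c_0=8.99$ otherwise. In this section we prove our main technical result.

\begin{theorem}\label{thm:technical}
We have $n\leq c_0\big(\prod_\sigma d_\sigma\big)^{1/m}$, where $\sigma$ runs over the non-compact embeddings.
\end{theorem}

\subsection{Definitions}

The group $\pi_1(C^\circ)$ acts on $\HH^m$ through the non-compact $\rho^\sigma$. Call $\gamma\in\pi_1(C^\circ)$ \emph{peripheral} if it is conjugate to a positive loop around some $x_i$. Its \emph{center} is the tuple of fixed points of the $\rho^\sigma(\gamma)$, which lies in $\HH^m$ or in $(\partial\HH)^m$. Define $h_{\gamma,\sigma}:\HH\to(0,\infty)$ by
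$$h_{\gamma,\sigma}=\alpha_{i,\sigma}\cosh r\quad\text{(elliptic case)},\qquad h_{\gamma,\sigma}=\frac1{2\pi\im w}\quad\text{(parabolic case)}.$$
Here $r$ is the distance to the fixed point, and $w$ is a coordinate in which $\rho^\sigma(\gamma)$ is $w\mapsto w+1$. For $c>0$, the \emph{collar} of $\gamma$ is the possibly empty set
$$W_\gamma(c)=\Big\{(w_\sigma)\in\HH^m:\ \prod_\sigma h_{\gamma,\sigma}(w_\sigma)<c^{-m}\Big\}.$$

\subsection{A cyclotomic inequality}

For $0<b\leq4$ put
$$M(b)=\max_{0\leq u\leq1/4}u^3(1-bu)=\begin{cases}(4-b)/256,&b\leq3,\\ 27/(256b^3),&b\geq3,\end{cases}$$
and
$$K(b)=\max\left\{\Big(\frac{2\pi}{8.99}\Big)^{16}\max\Big(1,\frac1{24b}\Big),\ \ b^7M(b)\right\}.$$

\begin{lemma}\label{lem:cyclotomic}
For $N\geq9$ we have $\prod_\zeta K(2-\zeta-\zeta^{-1})\leq1$, where $\zeta$ runs over the primitive $N$-th roots of unity.
\end{lemma}
\begin{proof}
Let
$$H(b)=-\frac34+\frac{10}3(2-b)+\frac58(2-b)^2=\frac{101}{12}-\frac{35}6b+\frac58b^2.$$
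We claim that
\begin{equation}\label{eq:pointwise}
\log K(b)\leq-H(b)-\log b\qquad(0<b\leq4).
\end{equation}

For the first entry of $K$, note that $16\log(8.99/2\pi)>5.73$. So it suffices to show that $H(b)+\log\max(b,1/24)\leq5.73$. For $b\leq1/24$ the left side is at most $101/12-\log24<5.24$. For $1/24\leq b\leq1/2$, the tangent line bound $\log b\leq5.5b-1-\log5.5$ gives
$$H(b)+\log b\leq\frac{89}{12}-\log5.5-\frac b3+\frac58b^2<5.72.$$
On $[1/2,4]$ the function $H(b)+\log b$ is decreasing, since its derivative is convex and is negative at both endpoints.

For the second entry, we show that $G(b)=H(b)+\log(b^8M(b))$ is negative. On $(0,3]$,
$$G''(b)=\frac54-\frac8{b^2}-\frac1{(4-b)^2}\leq G''(8/3)=-\frac7{16}.$$
Also $G(2)=\log2-3/4$ and $G'(2)=1/6$. So on this interval $G\leq\log2-3/4+2/63<0$. On $[3,4]$ we have $G''=5/4-5/b^2>0$, while $G(3)<0$ and $G(4)=\log108-59/12<0$. This proves \eqref{eq:pointwise}.

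Now average over $b=2-\zeta-\zeta^{-1}$. The average of $\log b$ is non-negative, as $b$ is a non-zero algebraic integer. For $N$ prime it equals $2\log N/(N-1)$. The average of $H$ is
$$\overline H=\frac12+\frac{20}3\cdot\frac{\mu(N)}{\varphi(N)}+\frac54\cdot\frac{\mu(N')}{\varphi(N')},\qquad N'=\frac N{\gcd(N,2)},$$
where $\mu$ and $\varphi$ are the M\"obius and Euler functions. It suffices that the two averages have non-negative sum.
\begin{itemize}
\item If $N$ is odd, $\overline H=\frac12+\frac{95}{12}\mu(N)/\varphi(N)$. This is negative only for $N=11,13$. For these the sum is $\frac12-(\frac{95}{12}-2\log N)/(N-1)>0$.
\item If $4\mid N$, then $\overline H=\frac12+\frac54\mu(N')/\varphi(N')$. This is positive, since $N'\geq6$ is even and so $\mu(N')=-1$ forces $\varphi(N')\geq8$.
\item If $N\equiv2\bmod4$, then $\overline H=\frac12+\frac{65}{12}\mu(N)/\varphi(N)$. This is negative only for $N=30$.
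\end{itemize}
For $N=30$ the four values of $b$ are $0.0437\ldots$, $1.7909\ldots$, $3.3382\ldots$ and $3.8270\ldots$. The corresponding values of $K$ are less than $0.0033$, $0.52$, $13.2$ and $22.7$. The product of these is less than $0.52$.
\end{proof}

\subsection{Disjointness of collars}

\begin{proposition}[Collar lemma]\label{prop:collar}
If the peripheral elements $\gamma,\gamma'$ have different centers, then $W_\gamma(c_0)\cap W_{\gamma'}(c_0)=\emptyset$.
\end{proposition}
\begin{proof}
Suppose $(w_\sigma)$ lies in both collars. Let $A=\rho(\gamma)$ and $A'=\rho(\gamma')$. The numbers
$$b=4-(\tr A)^2,\qquad b'=4-(\tr A')^2,\qquad \kappa=\tr[A,A']-2$$
lie in $\mathscr O_F$. When an embedding is fixed, we use the same letters for their images.

\emph{Case 1: some local monodromy has infinite order.} That monodromy is not semisimple, so every embedding of $F$ is non-compact. If $A$ were elliptic, we would have
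$$\prod_\sigma2\pi h_{\gamma,\sigma}\geq\prod_\sigma2\sin(\pi\alpha_{i,\sigma})=N_{F/\Q}(b)^{1/2}\geq1,$$
and its collar would be empty. So $A$ and $A'$ are parabolic. Their centers differ, so $\kappa\neq0$. At each embedding we may conjugate them to $\pm\left(\begin{smallmatrix}1&a\\0&1\end{smallmatrix}\right)$ and $\pm\left(\begin{smallmatrix}1&0\\a'&1\end{smallmatrix}\right)$. Then $\kappa=(aa')^2$, and
$$(2\pi)^2h_{\gamma,\sigma}h_{\gamma',\sigma}=\frac{|aa'|\,|w_\sigma|^2}{(\im w_\sigma)^2}\geq|\kappa|^{1/2}.$$
Multiplying over $\sigma$ gives $|N_{F/\Q}(\kappa)|<1$, a contradiction.

\emph{Case 2: all local monodromies have finite order.} If $A$ has order at most $8$ in $\PGL_2$, then $h_{\gamma,\sigma}\geq1/8$ and its collar is empty. So $A$ and $A'$ have order at least $9$. Put $t=\kappa/bb'$, and consider
$$\Pi=\kappa^6(\kappa+b)(\kappa+b')=(bb')^7\cdot t^3(1+bt)\cdot t^3(1+b't)\in\mathscr O_F.$$
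At any embedding, diagonalize $A$ inside $\SU(2)$ or $\SU(1,1)$. Then $\kappa$ is $b$ times the product of the off-diagonal entries of $A'$.

At a compact embedding this gives $t=-\frac14\sin^2\theta$, where $\theta$ is the angle between the two axes of rotation. So $-1/4\leq t\leq0$, and
\begin{equation}\label{eq:compact}
|\Pi|\leq b^7M(b)\cdot b'^7M(b').
\end{equation}

At a non-compact embedding it gives $t=\frac14\sinh^2\ell$, where $\ell$ is the distance between the two fixed points. The centers differ, so $t>0$ at some such embedding, and hence $\Pi\neq0$. Put $x=\cosh^2(\ell/2)$ and $y=\tanh^2(\ell/2)$. Then
$$t^3(1+bt)=x^8\big(y^3(1-y)^2+by^4\big)\leq x^8\max(b,1/24).$$
Here we used $y^3(1-y)^2\leq(1-y^4)/24$ for $0\leq y\leq1$, which follows from
$$1+y+y^2+y^3-24y^3(1-y)=(3y-2)^2\big(\tfrac83y^2+y\big)+\big(\tfrac73y^2-3y+1\big)>0.$$
Let $r,r'$ be the distances from $w_\sigma$ to the two fixed points. As $\ell\leq r+r'$ and $\log\cosh$ is convex, $x\leq\cosh r\cosh r'$. Also $b=4\sin^2(\pi\alpha_{i,\sigma})$, so $b\cosh^2r\leq(2\pi h_{\gamma,\sigma})^2$, and likewise for $\gamma'$. Therefore
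\begin{equation}\label{eq:noncompact}
|\Pi|\leq(2\pi h_{\gamma,\sigma})^{16}\max\Big(1,\frac1{24b}\Big)\cdot(2\pi h_{\gamma',\sigma})^{16}\max\Big(1,\frac1{24b'}\Big).
\end{equation}

Multiply \eqref{eq:compact} and \eqref{eq:noncompact} over all embeddings of $F$. Since $(w_\sigma)$ lies in both collars, Lemma~\ref{lem:cyclotomic} gives
$$|N_{F/\Q}(\Pi)|<\prod_{\sigma:F\to\mathbb R}K(\sigma b)\,K(\sigma b')\leq1.$$
This is impossible for a non-zero algebraic integer.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:technical}}

Fix $c>c_0$, and positive weights $\lambda_\sigma$, indexed by the non-compact embeddings, with $\prod\lambda_\sigma=1$. Let $\Omega=\frac1{2\pi}\sum\lambda_\sigma\omega_\sigma$ on $\HH^m$, and let $f=(f_\sigma)$, restricted to one fiber. We will move part of the mass of $f^*\Omega$ into the punctures.

For a center $p$, let $W_p$ be the union of the $W_\gamma(c)$ over all peripheral $\gamma$ with center $p$. The functions $\log h_{\gamma,\sigma}$ are $1$-Lipschitz. So by Proposition~\ref{prop:collar}, distinct sets $W_p$ are at distance at least $\log(c/c_0)$ in the sup metric.

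\emph{Step 1: modifying the potential.} If $p\in\HH^m$, take disk coordinates $w_\sigma$ centered at $p$, and put
$$u_\sigma=\log|w_\sigma|,\qquad U_0(u)=-\log(1-e^{2u}).$$
If $p$ is on the boundary, take half-plane coordinates with $p$ at infinity, and put
$$u_\sigma=-2\pi\im w_\sigma,\qquad U_0(u)=-\log(-u).$$
In both cases $U(u)=\sum\lambda_\sigma U_0(u_\sigma)$ is convex on $(-\infty,0)^m$ and increasing in each variable. As a function on $\HH^m$ it satisfies $dd^cU=\Omega$.

Membership in $W_p$ depends only on $u$. Let $E\subset(-\infty,0)^m$ correspond to the complement of $W_p$. It is non-empty, because $W_p$ is disjoint from its translate by any element which moves $p$. Define
$$\widehat U(u)=\sup_{v\in E}\big(U(v)+\nabla U(v)\cdot(u-v)\big).$$
This function is convex and non-decreasing in each variable. So it defines a plurisubharmonic function on $\HH^m$; where some $w_\sigma=0$ we take the decreasing limit. We have $\widehat U\leq U$, with equality on $E$.

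Thus $\psi_p=\widehat U-U$ is a non-positive function on $\HH^m$, which vanishes outside $W_p$ and satisfies $dd^c\psi_p+\Omega\geq0$. It does not depend on the coordinates chosen. Let $\Psi=\sum_p\psi_p$. Near any point at most one term is non-zero. So $dd^c\Psi+\Omega\geq0$, and $\Psi$ is invariant under $\pi_1(C^\circ)$. The function $\Psi\circ f$ descends to $C^\circ$. It is not identically $-\infty$, since each $f_\sigma$ is non-constant.

\emph{Step 2: the mass at a puncture.} Take a branch of $f$ near $x_i$, with local monodromy $\gamma$ and center $p$. In the elliptic case put $a=(\alpha_{i,\sigma})_\sigma$. In the parabolic case scale the coordinates so that $\gamma$ acts by $w_\sigma\mapsto w_\sigma+1$, and put $a=(1,\dots,1)$. We have $U_0'=\cosh r-1$ in the first case, and $U_0'=1/(2\pi\im w)$ in the second. So in both cases
$$a_\sigma U_0'(u_\sigma)=h_{\gamma,\sigma}-\alpha_{i,\sigma}.$$
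On $E$ we have $\prod h_{\gamma,\sigma}\geq c^{-m}$. The inequality of arithmetic and geometric means then gives
$$\nabla U(v)\cdot a\geq\nu_i:=\frac mc-\sum_\sigma\lambda_\sigma\alpha_{i,\sigma}\qquad(v\in E).$$
Hence $\widehat U(u-ta)\leq\widehat U(u)-t\nu_i$ for all $t\geq0$.

Let $z$ be a local coordinate at $x_i$, scaled so that the unit disk is small. By the local forms of $f_\sigma$ in Section~\ref{ss:period} and the maximum principle, there is $u^0\in(-\infty,0)^m$ with $u(f(z))\leq u^0+a\log|z|$ in each coordinate for $0<|z|\leq1$. Since $\Psi\leq\psi_p$,
$$(\Psi+U)\circ f\leq\widehat U\circ f\leq\widehat U(u^0)+\nu_i\log|z|.$$
The left side is subharmonic on the punctured disk and at most $U(u^0)$. So it extends subharmonically across $0$, and its $dd^c$ has mass at least $\nu_i$ at $0$. The function $U\circ f$ also extends subharmonically. It is $o(|\log|z||)$, so its $dd^c$ has no mass at $0$.

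\emph{Step 3: conclusion.} It follows that $dd^c(\Psi\circ f)+f^*\Omega$ is a positive measure on the compact curve $C$, with mass at least $\nu_i$ at $x_i$. Its total mass is $\int f^*\Omega$. So $\int f^*\Omega\geq\sum\nu_i$, which by \eqref{eq:degree} says that
$$\sum_\sigma\lambda_\sigma d_\sigma\geq\frac{mn}c.$$
Take $\lambda_\sigma=(\prod_\tau d_\tau)^{1/m}/d_\sigma$ and let $c$ tend to $c_0$. \qed

\section{Local systems of pullback type}

The following count extends that of Diarra \cite{Dia} for dominant families in genus zero.

\subsection{Counting branch points}

Let $\V$ be non-degenerate and of pullback type, with $j$ and $\mathbb W$ as in Definition~\ref{def:types}. Let $Y$ be the smooth completion of $Y^\circ$. For $y\in Y$, let $N_y\in\{1,2,\dots,\infty\}$ be the order of the local monodromy of $\mathbb W$, and let $S=\{y:N_y>1\}$. Put
$$\chi=2g(Y)-2+\sum_{y\in S}\Big(1-\frac1{N_y}\Big).$$
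Then $\chi>0$, since otherwise the monodromy of $\mathbb W$ would be virtually abelian.

\begin{remark}\label{rem:extend}
Write the hyperbolic orbifold $(Y,(N_y))$ as $\Lambda\backslash\HH$. A small loop around a divisor in $\sC^\circ\setminus\sU$ maps to a power of a loop around a point of $Y$, and has trivial monodromy. So it is trivial in $\Lambda$. The lift of $j$ to $\HH$ is therefore locally single-valued near $\sC^\circ\setminus\sU$, and extends by Riemann's theorem. Hence $\PP\V$ is pulled back from the orbifold on all of $\sC^\circ$, and in particular on every fiber.
\end{remark}

\begin{proposition}\label{prop:pullback}
We have $\delta\leq2g-2+5n/6$. If $\V$ is not of modular type, then $\delta\leq2g-2+3n/4$. If $\V$ is of modular type and $\delta=2g-2+5n/6$, then on a general fiber $j$ has degree $n$, has simple poles at $D$, and has all ramification indices equal to $3$ over $0$ and equal to $2$ over $1728$.
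\end{proposition}
\begin{proof}
On a general fiber, $j$ extends to a map $C\to Y$ of some degree $e\geq1$. A point over $y$ lies in $D$ exactly when its ramification index is not divisible by $N_y$. Let $n_y\leq e$ be the number of points of $D$ over $y$. Then $\sum_Sn_y=n$ and $|j^{-1}(y)|\leq n_y+(e-n_y)/N_y$.

By Riemann's existence theorem, the branch points outside $S$ determine $(C,D)$ up to finitely many choices. So $\delta$ is at most their number, and the Riemann--Hurwitz formula gives
\begin{equation}\label{eq:RH}
\begin{aligned}
\delta&\leq2g-2+|j^{-1}(S)|-e\big(2g(Y)-2+|S|\big)\\
&\leq2g-2+n-\Big(e\chi+\sum_{y\in S}\frac{n_y}{N_y}\Big).
\end{aligned}
\end{equation}

Let $\chi_t$ be obtained from $\chi$ by replacing each $N_y$ by $\min(N_y,t)$. If $\chi_t\geq0$, then
$$e\chi+\sum_S\frac{n_y}{N_y}\geq\sum_{N_y>t}n_y\Big(\frac1t-\frac1{N_y}\Big)+\sum_S\frac{n_y}{N_y}\geq\frac nt.$$
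So if $\chi_4\geq0$, then $\delta\leq2g-2+3n/4$.

If $\chi_4<0<\chi$, then $Y=\PP^1$, $|S|=3$, and the orders are $(2,3,N)$ with $7\leq N\leq\infty$. So $\V$ is of modular type. For such orders,
$$e\chi+\sum_S\frac{n_y}{N_y}=\frac n6+(e-n_\infty)\Big(\frac16-\frac1N\Big)+\frac{n_0}6+\frac{n_{1728}}3\geq\frac n6.$$
If $\delta=2g-2+5n/6$, then $e=n_\infty=n$ and equality holds throughout \eqref{eq:RH}. This gives the last assertion.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\subsection{The bound and the classification}

We need the following part of Tykhyy's conjecture.

\begin{theorem}[{\cite[Theorem C]{BM}}]\label{thm:BM}
Let $\rho:\pi_1(\Sigma_{0,n})\to\SL_2(\C)$ be Zariski-dense and non-scalar at each puncture. If its conjugacy class has finite mapping class group orbit, then $n\leq6$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}(1) and (2)]
Proposition~\ref{prop:pullback} gives both statements when $\V$ is of pullback type, so assume it is not. By Lemma~\ref{lem:m} we have $m\geq2$. Let $d_1\geq d_2$ be the two largest of the degrees $d_\sigma$. By Theorem~\ref{thm:technical} and Proposition~\ref{prop:deformation},
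$$n<9\sqrt{d_1d_2}\leq\frac92(d_1+d_2),\qquad\delta\leq2g-2+n-(d_1+d_2-1).$$
Hence $\delta<2g-1+7n/9$, which proves (2).

For (1) it suffices that $n\leq6(d_1+d_2-1)$. If $d_1+d_2\geq4$, this follows from $n<\frac92(d_1+d_2)$. If $d_1+d_2=3$, it follows from $n<9\sqrt2<13$. If $d_1=d_2=1$, then $n\leq8$, and only $n\in\{7,8\}$ remains.

In that case we know that $\delta\leq2g-3+n$, and we must exclude equality. For $g\geq1$ this is the second assertion of Proposition~\ref{prop:deformation}. For $g=0$, equality means that $\sM\to\sM_{0,n}$ is dominant. Then $\pi_1(\sM)$ has image of finite index in the mapping class group, and it fixes the conjugacy class of the monodromy on a fiber. This contradicts Theorem~\ref{thm:BM}.
\end{proof}

If some local monodromy has infinite order, then $d_1=d_2=1$ gives $n\leq2\pi$, and Theorem~\ref{thm:BM} is not needed.

\subsection{Proofs of the corollaries}

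\begin{lemma}\label{lem:lift}
A $\PGL_2(\C)$-local system on $\sC^\circ$ which lifts to $\SL_2(\C)$ on a fiber lifts to $\SL_2(\C)$ after a dominant \'etale base change on $\sM$.
\end{lemma}
\begin{proof}
The obstruction lies in $H^2(\sC^\circ,\Z/2)$. It vanishes on every fiber, so it vanishes in the \'etale cohomology of the geometric generic fiber. That fiber is the limit of the base changes by dominant \'etale maps.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:dynamics}]
After passing to a finite cover, $\pi_1(\sM)$ fixes the conjugacy class of $\rho$. By Schur's lemma, the projectivization of $\rho$ then extends to $\pi_1(\sC^\circ)$. Apply Lemma~\ref{lem:lift} and Theorem~\ref{thm:main}(1), with $\delta=3g-3+n-k$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:geometric}]
On a dense open subset of $C\setminus D$, the local system $\V$ is a summand of the cohomology of a smooth proper family. Spread out this family and $(C,D)$ over a smooth connected $\overline\Q$-variety $\sM$. The resulting family of curves is defined over $\overline\Q$ and has $(C,D)$ as a fiber, so $\delta\geq\operatorname{trdeg}(C,D)$.

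The group $\pi_1(\sM)$ permutes the finitely many isomorphism classes of irreducible summands of the cohomology. So $\V$ has finite orbit. As in the previous proof, after a base change $\PP\V$ extends over the family and lifts to $\SL_2$. Now apply Theorem~\ref{thm:main}. Remark~\ref{rem:extend} shows that the conclusion of part (2) holds on the given fiber.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:equality}]
For $n\geq18$ we have $2g-2+5n/6\geq2g-1+7n/9$, so $\V$ is of modular type. By Proposition~\ref{prop:pullback}, the fibers of $j$ over $0$, $1728$ and $\infty$ have the form $3E_2$, $2E_3$ and $D$. Put $L=\mathscr O(E_3-E_2)$. Then $L^2\simeq\mathscr O(E_2)$ and $L^3\simeq\mathscr O(E_3)$. Take for $a_2$ and $a_3$ suitably scaled equations of $E_2$ and $E_3$.
\end{proof}

\subsection{Examples}

\begin{proof}[Proof of Theorem~\ref{thm:main}(3)]
Put $k=\lceil n/6\rceil$ and $\ell=2g-2+n-k=\lfloor2g-2+5n/6\rfloor$. We construct a connected cover $j:C\to\PP^1$ of degree $6k$ with all ramification indices $3$ over $0$, all ramification indices $2$ over $1728$, exactly $n$ points over $\infty$, and $\ell$ further simple branch points. By Riemann--Hurwitz, such a cover has genus $g$.

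Take a connected planar trivalent graph with $2k$ vertices, allowing multiple edges. On its $6k$ half-edges it defines fixed-point-free permutations of orders $3$ and $2$, which generate a transitive group. Their product has $k+2$ cycles, one for each face. Multiplying by a transposition, we can split a non-trivial cycle or join two cycles. Now $\ell\equiv n-k-2\bmod2$, and $\ell\geq|n-k-2|$ unless $(g,n)=(1,1)$. So we can reach a permutation with $n$ cycles using exactly $\ell$ transpositions, and this gives the cover. For $(g,n)=(1,1)$, use the modular curve of the commutator subgroup of $\PSL_2(\Z)$.

Let the $\ell$ simple branch points vary. After an \'etale base change we obtain a family of $n$-pointed curves, with $D=j^{-1}(\infty)$. The standard $\PSL_2(\Z)$-local system pulls back to a local system on $\sC^\circ$. On a fiber its monodromy has finite index in $\PSL_2(\Z)$ and is parabolic at each puncture. As $\pi_1(C^\circ)$ is free, Lemma~\ref{lem:lift} gives a non-degenerate lift.

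The factorization \eqref{eq:KS} applies to the period map of this local system. Its critical points are the $\ell$ simple ramification points, and its critical values vary independently. So the Kodaira--Spencer map has rank $\ell$, and $\delta=\ell$.
\end{proof}

\subsection{Table}

The bounds proved above are as follows. The last line combines Proposition~\ref{prop:deformation} with the case $c_0=2\pi$ of Theorem~\ref{thm:technical}.

\begin{center}
\begin{tabular}{|l|l|}
\hline
Non-degenerate local system & Number of moduli\\
\hline
Arbitrary & $\delta\leq2g-2+5n/6$ (optimal for $n\geq1$)\\
Pullback type, not modular type & $\delta\leq2g-2+3n/4$\\
Not of pullback type & $\delta<2g-1+7n/9$\\
The same, with a parabolic puncture & $\delta\leq2g-1+(1-1/\pi)n$\\
\hline
\end{tabular}
\end{center}

\end{document}
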